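\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.32in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}

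\title{Non-Divergence of Random Walks on Quotients of Lie Groups by Arbitrary Discrete Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected real Lie group. Let $\mu$ be a probability measure on $G$ with finite first moment, such that the Zariski closure of the adjoint group it generates has no non-compact amenable quotient. We show that for every discrete subgroup $\Gamma$, the $\mu$-random walk on $G/\Gamma$ keeps an injectivity radius comparable to the initial one. This holds with probability $1-\epsilon$ at each time, and almost surely for a proportion $1-\epsilon$ of the time, with constants independent of $\Gamma$. Moreover, the walk reaches a fixed thick part unless an invariant abelian subgroup meets the stabilizer in a lattice of small covolume. These results extend the recurrence theorems of Eskin--Margulis, Benoist--Quint and B\'enard--de Saxc\'e from lattices to all discrete subgroups. They also extend the theorem of Gelander--Levit--Margulis on stationary actions from spherical measures to Zariski dense ones. Finally, we show that Ratner's non-divergence conjecture for unipotent flows, established by Buenger and Zheng in real rank one, is false over local fields of positive characteristic, even in rank one.
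\end{abstract}

\section{Background and Statements}

Let $G$ be a connected real Lie group with Lie algebra $\g$, let $\Gamma$ be a discrete subgroup, and let $X=G/\Gamma$. When $\Gamma$ is a lattice, the theorems of Margulis \cite{M} and Dani \cite{D} keep unipotent trajectories in a compact set for most of the time. Kleinbock and Margulis \cite{KM} made this quantitative.

In infinite volume a trajectory may leave every compact set. The natural substitute for a compact set is then the \emph{thick part} $X_\delta$, the set of points whose injectivity radius is at least $\delta$. Ratner \cite[page 230]{Rat} posed the non-divergence problem for arbitrary discrete subgroups in these terms. Buenger and Zheng \cite{BZ} solved it for semisimple groups of rank one and their products, under hypotheses on torsion.

There is a parallel theory for random walks. Let $\mu$ be a probability measure on $G$, let $g_1,g_2,\dots$ be independent with law $\mu$, and for $x\in X$ put
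$$x_n=g_n\cdots g_1x .$$
Let $H$ be the Zariski closure in $\GL(\g)$ of the group generated by $\Ad(\supp\mu)$, and put $N(g)=\max(\|\Ad g\|,\|\Ad g^{-1}\|)$. The measure $\mu$ has a \emph{finite first moment} if $\log N$ is integrable. It has an \emph{exponential moment} if some positive power of $N$ is integrable.

For lattices, Eskin and Margulis \cite{EM} proved that the laws of the $x_n$ form a tight family when $G$ is semisimple and $\mu$ is Zariski dense with an exponential moment. Benoist and Quint \cite{BQ} obtained this for lattices in all Lie groups, assuming that $H$ is semisimple. B\'enard and de Saxc\'e \cite{BdS} weakened the moment condition to a finite first moment.

For arbitrary discrete subgroups of a semisimple group, Gelander, Levit and Margulis \cite{GLM} proved recurrence to the thick part for a specially chosen measure that is bi-invariant under a maximal compact subgroup. Their theorem is what keeps limits of conjugates discrete in the work of Fr\k{a}czyk and Gelander \cite{FG}. Its proof shows that one step of the walk is likely to expand all the small elements of $\Gamma$ at once. This cannot happen in general when $H$ is a proper subgroup, since $H$ may preserve a subspace spanned by small elements. One is led to the following.

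\begin{problem}
Do the recurrence theorems for lattices hold for every discrete subgroup, with the thick part in place of a compact set?
\end{problem}

We give a positive answer under the assumption
\begin{center}
$(*)$\quad $\mu$ has a finite first moment, and every amenable quotient of $H$ is compact.
\end{center}
This covers all semisimple $H$, and also non-reductive groups such as $\SL(k,\R)\ltimes\R^k$ for $k\geqslant2$. The radius $r_0>0$ below depends only on $G$ and on a norm on $\g$ (see Section~\ref{sec:two}).

\begin{theorem}\label{main}
Suppose $\mu$ satisfies $(*)$. For every $\epsilon\in(0,1)$ there exists $c_\epsilon>0$, depending only on $G$, $\mu$ and $\epsilon$, with the following property. For any discrete subgroup $\Gamma$, any $0<\delta\leqslant r_0$ and any $x\in X_\delta$,
\begin{equation*}
\Prob\left(x_n\notin X_{c_\epsilon\delta}\right)\leqslant\epsilon\quad\text{for all }n\geqslant0,
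\end{equation*}
and almost surely the set $\{n:x_n\notin X_{c_\epsilon\delta}\}$ has upper density at most $\epsilon$. If $\mu$ has an exponential moment, one can take $c_\epsilon=c\,\epsilon^{C}$, where $c,C>0$ depend only on $G$ and $\mu$.
\end{theorem}

\begin{remark}
When $\Gamma$ is a lattice, $X_\delta$ is compact, so Theorem~\ref{main} contains the non-escape theorems for real Lie groups in \cite{EM}, \cite{BQ} and \cite{BdS}. In general, it shows that every limit of the laws of the stabilizers of $x_n$ in the Chabauty space is carried by discrete subgroups. Some condition on amenable quotients is necessary. A diagonal matrix can have divergent orbits, and Breuillard \cite{Br} found non-recurrent walks on unipotent groups.
\end{remark}

Let $S$ be the smallest closed normal subgroup of $H$ with amenable quotient. The next theorem says when the thick part can be chosen independently of the starting point. It is the counterpart for random walks of the dichotomies of Dani \cite{D} and of Buenger and Zheng \cite{BZ}.

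\begin{theorem}\label{uniform}
Suppose $\mu$ satisfies $(*)$, and let $\epsilon\in(0,1)$. For any discrete subgroup $\Gamma$, any $x=g\Gamma\in X$ and any $0<\delta\leqslant c_\epsilon r_0$, one of the following holds.
\begin{enumerate}
\item $\Prob(x_n\notin X_\delta)\leqslant\epsilon$ for all large $n$, and almost surely $\{n:x_n\notin X_\delta\}$ has upper density at most $\epsilon$.
\item There is a nontrivial closed connected abelian subgroup $L$ of $G$, with $S$-invariant Lie algebra, such that $g\Gamma g^{-1}\cap L$ is a lattice in $L$ of covolume at most $(\delta/c_\epsilon)^{\dim L}$.
\end{enumerate}
\end{theorem}

In the second case the covolume is constant along the walk. By Minkowski's theorem, the injectivity radius then never exceeds a constant multiple of $\delta/c_\epsilon$. For Zariski dense measures on semisimple groups the second case does not occur.

\begin{theorem}\label{dense}
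Suppose that $G$ is semisimple without compact factors, that $\mu$ has a finite first moment, and that $H\supseteq\Ad(G)$. Put $\delta_\epsilon=c_\epsilon r_0$. There exists $C>0$ such that for any $\epsilon\in(0,1)$, any discrete subgroup $\Gamma$, any $0<\eta\leqslant r_0$ and any $x\in X_\eta$,
$$\Prob\left(x_n\notin X_{\delta_\epsilon}\right)\leqslant\epsilon\quad\text{for all }n\geqslant C\log(2/\eta).$$
\end{theorem}

In particular, the conjugating element in the Kazhdan--Margulis theorem \cite{KaM} can be taken from any prescribed Zariski dense subgroup, with a neighborhood depending only on that subgroup.

\begin{corollary}\label{stationary}
Let $G$ and $\mu$ be as in Theorem~\ref{dense}. Let $\nu$ be a $\sigma$-finite $\mu$-stationary measure on a standard Borel $G$-space $\Omega$, and suppose that almost every stabilizer is discrete. Let $\Omega_\delta$ be the set of points with injectivity radius at least $\delta$. Then
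$$\nu(\Omega_{\delta_\epsilon})\geqslant(1-\epsilon)\,\nu(\Omega).$$
In particular, $\nu$ is finite as soon as $\nu(\Omega_{\delta_{1/2}})$ is finite. If $\mu$ has an exponential moment and $\nu(\Omega)=1$, then $\nu(\Omega\setminus\Omega_\delta)\leqslant C\delta^\alpha$ for $0<\delta\leqslant r_0$, where $C,\alpha>0$ depend only on $G$ and $\mu$.
\end{corollary}

For bi-invariant $\mu$, the last estimate is the main theorem of \cite{GLM} over $\R$. Here $\mu$ may, for example, be finitely supported on a thin group.

Both \cite{BZ} and the present paper rely on the fact that small elements generate a group which is nearly an additive lattice of bounded rank. This is false in positive characteristic, and we show that non-divergence of unipotent flows is false there as well. For comparison, it does hold for the standard arithmetic lattices \cite{Gh}.

\begin{theorem}\label{charp}
Let $\mathbb K$ be a local field of characteristic $p>0$. Let $\mathcal G$ be $\SL(3,\mathbb K)$ or, if $p$ is odd, a quasi-split unitary group $\SU(3)$ over $\mathbb K$, which has rank one. There exist a discrete subgroup $\Gamma$ of $\mathcal G$, a one-parameter unipotent subgroup $\{u_t\}_{t\in\mathbb K}$, and radii $T_j\to\infty$, such that for every neighborhood $\mathcal N$ of the identity,
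$$\lim_{j\to\infty}\frac{\vol\{|t|\leqslant T_j:\ \mathcal N\cap u_t\Gamma u_{-t}\neq\{e\}\}}{\vol\{|t|\leqslant T_j\}}=1 .$$
\end{theorem}

\begin{remark}
The idea of passing from small elements to the additive span of their logarithms is taken from \cite{BZ}, where it is used for 2-step nilpotent groups. Our height function is modelled on that of Benoist and Quint \cite{BQ}. Its logarithmic form, and the use of stochastic domination under a first moment, follow B\'enard and de Saxc\'e \cite{BdS}.

The new difficulty is that there is no ambient lattice. The subgroups that govern the height have small covolume, but they may be generated by long vectors, so the Zassenhaus lemma at $x$ says nothing about them. We use the Kleinbock--Margulis theorem to find another point of the $S$-orbit of $x$ at which these subgroups do have short generators, and we apply the Zassenhaus lemma there. We do not classify stationary measures, and we make no attempt to optimize the exponents.
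\end{remark}

\section{Notations and Preliminaries}\label{sec:two}

Until Section~\ref{sec:charp} we assume $(*)$. Let $d=\dim\g$. For $g\in G$ we write $gv$ for the adjoint action on $\g$ and on its exterior powers. The letters $C,c$ denote positive constants which never depend on $\Gamma$ or $x$.

\subsection{The group $S$ and a family of norms}

Let $\mathfrak h$ be the Lie algebra of $H$, and let $\mathfrak m$ be the sum of the non-compact simple ideals of a Levi factor of $\mathfrak h$. Let $Z\in\mathfrak m$ be the sum of the positive restricted coroots. In any finite dimensional representation of $\mathfrak m$, the element $Z$ is diagonalizable, with integer eigenvalues and trace zero.

The eigenspaces of $\ad Z$ in $\mathfrak h$ with nonzero eigenvalue generate an ideal $\mathfrak s$ containing $\mathfrak m$. It is the smallest ideal with amenable quotient, and $S$ is the corresponding connected subgroup. We record four consequences.
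\begin{enumerate}
\item[(S1)] $S$ is generated by unipotent one-parameter subgroups, and $\mathfrak s=[\mathfrak s,\mathfrak s]$.
\item[(S2)] $S\subseteq\Ad(G)$. Indeed, $\mathfrak s$ is perfect, and the derived algebra of the algebraic hull of $\ad\g$ is contained in $\ad\g$ \cite[Corollary 7.9]{Bo}.
\item[(S3)] If $Z$ has no positive eigenvalue on an $S$-module, then $S$ acts trivially on that module.
\item[(S4)] Every $H$-conjugate of $Z$ is an $S$-conjugate of $Z$. This follows from the conjugacy of Levi factors, of maximal split tori and of Weyl chambers.
\end{enumerate}
By $(*)$ we have $H=KS$, where $K$ is a maximal compact subgroup of $H$. Fix a $K$-invariant inner product on $\g$, and give the exterior powers the induced norms.

Let $J\geqslant1$ be an integer bounding the eigenvalues of $Z$ on all the spaces $V=\wedge^i\g$. For $0\leqslant j\leqslant J$, let $F_j\subseteq V$ be the largest $S$-submodule on which all eigenvalues of $Z$ are less than $j$. By (S4), each $F_j$ is $H$-invariant. We have $F_0=0$. By (S3), $F_1$ is the space of $S$-fixed vectors, so $H$ acts on $F_1$ by isometries. Write $\|v+F_j\|$ for the distance from $v$ to $F_j$, and for $m\geqslant0$ define
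$$\|v\|_m=\sum_{j=0}^Je^{jm}\,\|v+F_j\| .$$
This is a continuous non-decreasing function of $m$, and
\begin{equation}\label{growth}
\|v\|\leqslant\|v\|_0\leqslant(J+1)\|v\|,\qquad \|v\|_{m+b}\leqslant e^{Jb}\|v\|_m\quad(b\geqslant0).
\end{equation}

\begin{lemma}\label{curve}
There is a polynomial map $\sigma:\R\to S$ such that, with $h_m(t)=e^{mZ}\sigma(t)$,
$$C^{-1}\|v\|_m\leqslant\sup_{t\in[0,1]}\|h_m(t)v\|\leqslant C\|v\|_m\qquad\text{for all $m\geqslant0$ and $v\in V$.}$$
\end{lemma}
\begin{proof}
Choose finitely many elements of $S$ whose images span the linear span of $S$ in $\mathrm{End}(\wedge\g)$. By (S1) each of them is a product of unipotent elements. Lagrange interpolation therefore gives a polynomial map $\sigma:\R\to S$ which takes all these values on $[0,1]$.

Let $\pi_j$ be the spectral projection of $Z$ for the eigenvalues at least $j$. The seminorm $v\mapsto\sup_{t\in[0,1]}\|\pi_j\sigma(t)v\|$ vanishes exactly when $\pi_j$ kills the span of $Sv$, that is, when $v\in F_j$. It is therefore equivalent to $\|v+F_j\|$. Both inequalities follow by decomposing $\sigma(t)v$ into eigenvectors of $Z$.
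\end{proof}

Put $\ell(g)=\log(3N(g)^{2d})$. Then $\ell(gg')\leqslant\ell(g)+\ell(g')$.

\begin{lemma}\label{step}
Let $g\in G$ with $\Ad g\in H$, let $v\in V$, and let $m\geqslant0$.
\begin{enumerate}
\item $\|gv\|_{m+\ell(g)}\geqslant\|v\|_m$.
\item Suppose that $0\leqslant s\leqslant m$, that $\ell(g)\leqslant m$, and that $\|gv+F_j\|\geqslant2e^{Js}\|v+F_j\|$ for $1\leqslant j\leqslant J$. Then $\|gv\|_{m-s}\geqslant\|v\|_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $N=N(g)$ and $\|v\|'_m=\|v\|_m-\|v\|$, so that $\|v\|_m'\geqslant e^m\|v+F_1\|$. Split $v$ into its components in $F_1$ and $F_1^\perp$. Since $g$ is an isometry on $F_1$, we get
$$\|gv\|\geqslant\|v\|-2N^d\|v+F_1\| .$$
In the first case,
$$\|gv\|'_{m+\ell(g)}\geqslant e^{\ell(g)}N^{-d}\|v\|'_m=3N^d\|v\|'_m .$$
In the second case, $\|gv\|'_{m-s}\geqslant2\|v\|'_m$ and $e^m\geqslant2N^d$. In both cases the lower bound is at least $\|v\|'_m+2N^d\|v+F_1\|$. Adding the bound for $\|gv\|$ proves the lemma.
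\end{proof}

The following lemma is the only place where the Zariski density of $\mu$ in $H$ is used.

\begin{lemma}\label{expand}
There exists $c_0>0$ such that for each of the quotients $E=V/F_j$ with $1\leqslant j\leqslant J$,
$$\sup_{v\in E\setminus\{0\}}\Prob\big(\|g_n\cdots g_1v\|<e^{c_0n}\|v\|\big)\longrightarrow0\qquad(n\to\infty).$$
\end{lemma}
\begin{proof}
We first show that every nonzero $H$-submodule $E'$ of $E$ has a positive top Lyapunov exponent. By the maximality of $F_j$, the element $Z$ has a positive eigenvalue on $E'$. So $E'$ has an irreducible subquotient $E''$ on which $S$ acts nontrivially. As $S$ is normal in $H$, it fixes no nonzero vector of $E''$. By $(*)$ and (S1), $H$ acts on $E''$ with determinant $\pm1$.

Suppose that $\supp\mu$ preserves a probability measure on the projective space of $E''$. The stabilizer of such a measure is real algebraic \cite[Theorem 3.2.4]{Z}, so $S$ preserves it too. By Poincar\'e recurrence, each unipotent one-parameter subgroup of $S$ fixes the support pointwise. By (S1) this gives an $S$-fixed vector, a contradiction. Furstenberg's criterion \cite{F} states that, for a unimodular action without an invariant probability measure on projective space, the top exponent is positive. This applies to $E''$, and so the top exponent of $E'$ is positive.

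Let $\nu$ be an ergodic stationary probability measure on the projective space of $E$. By Furstenberg and Kifer \cite{FK}, the integral $\iint\log(\|gv\|/\|v\|)\,d\mu\,d\nu$ is the top exponent of an invariant subspace, and only finitely many values occur. Hence this integral is at least some $\beta>0$ for every stationary $\nu$. Limits of Ces\`aro averages are stationary, so there exists $n_1$ with
$$\E\log\big(\|g_{n_1}\cdots g_1v\|/\|v\|\big)\geqslant\beta n_1/2\qquad\text{for all }v\neq0 .$$
Now cut the walk into blocks of length $n_1$. The increments of $\log\|g_n\cdots g_1v\|$ over the blocks have conditional expectation at least $\beta n_1/2$. They are dominated in absolute value by independent, identically distributed integrable variables which do not depend on $v$. Truncation and Chebyshev's inequality for martingales give the claim for any $c_0<\beta/2$.
\end{proof}

\subsection{Discrete subgroups of $\g$}

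Let $\Delta$ be a discrete additive subgroup of $\g$, and let $v_\Delta$ be the wedge product of a basis. We write $\|\Delta\|=\|v_\Delta\|$ for the covolume, and $\|\Delta\|_m=\|v_\Delta\|_m$. Both are $1$ for $\Delta=\{0\}$. Let $d_1(\Delta)$ be the length of a shortest nonzero vector.

By Minkowski's theorem, a subgroup $\Delta$ of rank $i\geqslant1$ has a basis $Y_1,\dots,Y_i$ with $\prod_j\|Y_j\|\leqslant C\|\Delta\|$. Consequently
\begin{equation}\label{mink}
d_1(\Delta)^i\leqslant C\|\Delta\|,\qquad \max_j\|Y_j\|\leqslant C\,\|\Delta\|\,d_1(\Delta)^{1-i}.
\end{equation}
If $\Lambda$ is discrete and the subspaces $W,W'$ are spanned by elements of $\Lambda$, then \cite[Lemma 5.6]{EMM}
\begin{equation}\label{submod}
\|\Lambda\cap W\cap W'\|\cdot\|\Lambda\cap(W+W')\|\leqslant\|\Lambda\cap W\|\cdot\|\Lambda\cap W'\| .
\end{equation}
We use quantitative non-divergence in the following weak form.

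\begin{theorem}[{\cite{KM}, \cite[Theorem 2.2]{K}}]\label{KMthm}
For every $k\geqslant1$ there exists $c>0$, depending only on $k$ and $d$, with the following property. Let $h:\R\to\GL(\g)$ be a polynomial map of degree at most $k$, let $\Delta\subseteq\g$ be a nonzero discrete subgroup, and let $0<\rho\leqslant1$. Suppose that
$$\sup_{t\in[0,1]}\|h(t)\Delta'\|\geqslant\rho^{\rank\Delta'}\qquad\text{for all nonzero subgroups }\Delta'\subseteq\Delta .$$
Then $d_1(h(t)\Delta)\geqslant c\rho$ for all $t$ in a subset of $[0,1]$ of measure at least $2/3$.
\end{theorem}

The references treat subgroups of full rank. The general case follows by adjoining to $\Delta$ sufficiently long vectors orthogonal to it.

\subsection{The thick part}

Let $\mathfrak b_r$ be the open ball of radius $r$ about $0$ in $\g$, and let $B_r=\exp\mathfrak b_r$. Fix $0<r_0\leqslant1$ with the following three properties.
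\begin{itemize}
\item The exponential map is a diffeomorphism from $\mathfrak b_{r_0}$ onto $B_{r_0}$.
\item $\|\ad Y\|<\log2$ for all $Y\in\mathfrak b_{r_0}$.
\item The intersection of $B_{r_0}$ with any discrete subgroup lies in a connected nilpotent Lie subgroup of $G$.
\end{itemize}
The last property is the Zassenhaus lemma \cite[Theorem 8.16]{R}. Write $G_x$ for the stabilizer of $x$, and for $0<\delta\leqslant r_0$ put
$$X_\delta=\{x\in X:G_x\cap B_\delta=\{e\}\}.$$

\section{Linearization of Small Elements}

For $x\in X$ let $\cX_x=\{Y\in\g:\exp Y\in G_x\}$. This is a closed set, and $x\in X_\delta$ if and only if $\cX_x\cap\mathfrak b_\delta=\{0\}$.

\begin{definition}
Let $\cL_x$ be the family of all nonzero additive subgroups of $\g$ contained in $\cX_x$.
\end{definition}

The point $0$ is isolated in $\cX_x$, so every member of $\cL_x$ is discrete. Also $\cL_{gx}=g\cL_x$. The sum of two members of $\cL_x$ need not be discrete. The next two lemmas give a case in which it is.

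\begin{lemma}\label{zass}
The set $\cX_x\cap\mathfrak b_{r_0}$ generates a nilpotent subalgebra of $\g$.
\end{lemma}
\begin{proof}
Let $\mathfrak n$ be the Lie algebra of a connected nilpotent subgroup containing $G_x\cap B_{r_0}$. For each $Y\in\cX_x\cap\mathfrak b_{r_0}$, choose $\widetilde Y\in\mathfrak n$ with $\exp\widetilde Y=\exp Y$.

By the choice of $r_0$, the operator $\ad Y$ is the sum of the logarithm series of $\Ad(\exp Y)$. On $\mathfrak n$ this series is finite and equals $\ad\widetilde Y$. So $Y-\widetilde Y$ centralizes $\mathfrak n$.

Any vector centralizing $\mathfrak n$ is fixed by $\Ad(\exp\widetilde Y)=\Ad(\exp Y)$. It therefore commutes with $Y$ as well as with $\widetilde Y$. Thus the differences $Y-\widetilde Y$ commute with each other and with $\mathfrak n$. Together with $\mathfrak n$ they span a nilpotent subalgebra, which contains every $Y$.
\end{proof}

\begin{lemma}\label{additive}
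There is an integer $k_0\geqslant1$, depending only on $d$, with the following property. If $Y_1,\dots,Y_{2d}\in\cX_x$ generate a nilpotent subalgebra, then $k_0(\Z Y_1+\dots+\Z Y_{2d})\subseteq\cX_x$.
\end{lemma}
\begin{proof}
Let $\mathfrak f$ be the free $d$-step nilpotent real Lie algebra on generators $\xi_1,\dots,\xi_{2d}$. The elements $\exp\xi_j$ generate a lattice $\Lambda$ in the simply connected group $\exp\mathfrak f$. By a theorem of Moore \cite[Section 5.4]{CG}, $\Lambda$ has a subgroup $\Lambda_1$ of finite index such that $\log\Lambda_1$ is an additive group.

Choose $k_0$ with $\exp(k_0\xi_j)\in\Lambda_1$ for all $j$. Then $k_0\sum_j\Z\xi_j\subseteq\log\Lambda$. The map $\xi_j\mapsto Y_j$ induces a homomorphism $\exp\mathfrak f\to G$ which sends $\Lambda$ into $G_x$, and the lemma follows.
\end{proof}

\section{A Height Function}

\subsection{Definition and basic properties}

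Let $0<r\leqslant r_0$, and let $A\geqslant1$ be a large parameter. It will be fixed in Section~\ref{sec:drift}, independently of $r$. Put $D=d^2+1$ and
$$\theta_i=r^i\,e^{-Ai(D-i)}\qquad(0\leqslant i\leqslant d).$$
These numbers satisfy $\theta_0=1$ and
\begin{equation}\label{convex}
\theta_{i-j}\,\theta_{i+j}=e^{2Aj^2}\theta_i^2 .
\end{equation}

\begin{definition}
The \emph{height} of $x\in X$ is
$$M(x)=\inf\left\{m\geqslant0:\ \|\Delta\|_m\geqslant\theta_{\rank\Delta}\text{ for all }\Delta\in\cL_x\right\}\in[0,\infty].$$
\end{definition}

The infimum is attained when it is finite. For $m\geqslant0$, the set of $g\in G$ with $M(gx)>m$ is open, so $g\mapsto M(gx)$ is measurable.

\begin{lemma}\label{basic}
If $A$ is large enough, the following hold.
\begin{enumerate}
\item If $x\in X_r$, then $M(x)=0$.
\item If $M(x)\leqslant m$, then $x\in X_\delta$ for $\delta=(J+1)^{-1}e^{-Jm}\theta_1$.
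\item $M(gx)\leqslant M(x)+\ell(g)$ whenever $\Ad g\in H$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x\in X_r$ and $\Delta\in\cL_x$ has rank $i$, then \eqref{mink} gives $\|\Delta\|_0\geqslant r^i/C\geqslant\theta_i$. For the second claim, apply the definition and \eqref{growth} to the group $\Z Y$, where $Y\in\cX_x$ is nonzero. The third claim follows from Lemma~\ref{step}(1).
\end{proof}

\subsection{Critical subgroups}

The following lemma is the key step. It produces short generators after a move along the $S$-orbit.

\begin{lemma}\label{short}
There is a constant $A_1$ with the following property. Let $b,m\geqslant0$ and $A\geqslant A_1+b$. Let $\Delta\subseteq\g$ be a discrete subgroup of rank $i\geqslant1$ such that
$$\|\Delta\|_m\leqslant e^b\theta_i,\qquad\|\Delta'\|_m\geqslant\theta_{\rank\Delta'}\ \text{ for all }\Delta'\subseteq\Delta\text{ of rank less than }i .$$
Then $h_m(t)\Delta$ has a basis contained in $\mathfrak b_r$, for all $t$ in a subset of $[0,1]$ of measure at least $2/3$.
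\end{lemma}
\begin{proof}
Put $\rho=\min\big(re^{-AD},\|\Delta\|_m^{1/i}\big)$. Every nonzero subgroup $\Delta'\subseteq\Delta$, including those of rank $i$, satisfies $\|\Delta'\|_m\geqslant\rho^{\rank\Delta'}$. The degree of $h_m$ does not depend on $m$. So Lemma~\ref{curve} and Theorem~\ref{KMthm} give $d_1(h_m(t)\Delta)\geqslant c\rho$ for $t$ in a set of measure at least $2/3$.

For such $t$, Lemma~\ref{curve} and \eqref{mink} show that $h_m(t)\Delta$ has a basis of vectors of length at most $C\|\Delta\|_m\rho^{1-i}$. If $\rho=re^{-AD}$, this length is at most
$$Ce^b\,r\,e^{A(i^2-D)}\leqslant Ce^{b-A}r .$$
Otherwise it equals $C\rho\leqslant Ce^{-A}r$. Both bounds are less than $r$ when $A_1$ is large.
\end{proof}

Let $B>0$, and suppose that $B<M(x)<\infty$. We call $\Delta\in\cL_x$ \emph{$B$-critical} if
$$\|\Delta\|_{M(x)-B}<\theta_{\rank\Delta}.$$
Such subgroups exist, by the definition of $M(x)$.

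\begin{proposition}\label{unique}
Let $B>0$, and let $A$ be sufficiently large in terms of $B$. If $B<M(x)<\infty$, then all $B$-critical subgroups of a given rank span the same subspace of $\g$. This subspace generates a nilpotent subalgebra.
\end{proposition}
\begin{proof}
Let $m=M(x)$. Let $\Delta,\Delta'$ be $B$-critical of rank $i$, with spans $W,W'$. By \eqref{growth},
\begin{equation}\label{near}
\|\Delta\|_m,\ \|\Delta'\|_m\leqslant e^{JB}\theta_i .
\end{equation}
All nonzero subgroups of $\Delta$ and $\Delta'$ belong to $\cL_x$, so Lemma~\ref{short} applies to both with $b=JB$. Two subsets of $[0,1]$ of measure at least $2/3$ intersect. Hence there is a single $t_0$ for which both $h_m(t_0)\Delta$ and $h_m(t_0)\Delta'$ have bases in $\mathfrak b_{r_0}$.

By (S2), $h_m(t_0)=\Ad g$ for some $g\in G$. Lemma~\ref{zass}, applied at the point $gx$, shows that these two bases together generate a nilpotent subalgebra. Applying $g^{-1}$, we see that $W+W'$ generates a nilpotent subalgebra.

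Put $\Lambda=\Delta+\Delta'$. By Lemma~\ref{additive}, $k_0\Lambda\in\cL_x$, and in particular $\Lambda$ is discrete. Let $i+j$ be its rank. Then $\Lambda_0=\Lambda\cap W\cap W'$ has rank $i-j$. By \eqref{submod},
$$\|h_m(t)\Lambda_0\|\cdot\|h_m(t)\Lambda\|\leqslant\|h_m(t)\Delta\|\cdot\|h_m(t)\Delta'\|\qquad\text{for every }t .$$
The squares of the two factors on the left are polynomials in $t$ of bounded degree. For such polynomials, the supremum of the product on $[0,1]$ is at least a constant times the product of the suprema. So Lemma~\ref{curve} and \eqref{near} give
$$\|\Lambda_0\|_m\|\Lambda\|_m\leqslant Ce^{2JB}\theta_i^2 .$$

On the other hand, $k_0\Lambda\in\cL_x$, and $k_0\Lambda_0$ is either zero or in $\cL_x$. Since $m=M(x)$, equation \eqref{convex} gives
$$\|\Lambda_0\|_m\|\Lambda\|_m\geqslant k_0^{-2d}\,\theta_{i-j}\theta_{i+j}=k_0^{-2d}e^{2Aj^2}\theta_i^2 .$$
For large $A$ these two estimates force $j=0$, that is, $W=W'$.
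\end{proof}

\subsection{Points of infinite height}

\begin{proposition}\label{infinite}
Let $A\geqslant A_1$, and suppose that $M(x)=\infty$. Then there is a nontrivial closed connected abelian subgroup $L$, with $S$-invariant Lie algebra, such that $G_x\cap L$ is a lattice in $L$ of covolume at most $r^{\dim L}$.
\end{proposition}
\begin{proof}
For each $n$ there exists $\Delta_n\in\cL_x$ with $\|\Delta_n\|_n<\theta_{\rank\Delta_n}$. The numbers $d_1(\Delta_n)$ are bounded below. So by \eqref{mink} the $\Delta_n$ have bounded bases, and their covolumes are bounded away from zero. Pass to a subsequence along which the rank is constant and the bases converge. Since $\cX_x$ is closed, the limit is a group $\Delta\in\cL_x$ satisfying
\begin{equation}\label{trap}
\|\Delta\|_m\leqslant\theta_{\rank\Delta}\qquad\text{for all }m\geqslant0 .
\end{equation}
Among all members of $\cL_x$ satisfying \eqref{trap}, choose $\Delta$ of least rank $i$. By \eqref{trap} we have $v_\Delta\in F_1$, so the span $W$ of $\Delta$ is $S$-invariant.

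Only finitely many subgroups of $\Delta$ have covolume at most $1$. None of the nonzero subgroups of rank less than $i$ satisfies \eqref{trap}. Hence the hypotheses of Lemma~\ref{short} hold with $b=0$ for all large $m$. We obtain $g\in G$ with $\Ad g\in S$ such that $g\Delta$ has a basis $Y_1,\dots,Y_i$ in $\mathfrak b_r$. By Lemma~\ref{zass}, the subspace $W=gW$ generates a nilpotent subalgebra.

Let $\mathfrak l$ be the last nonzero term of the descending central series of this subalgebra, and say it is the $k$-th term. Then $\mathfrak l$ is abelian and $S$-invariant, and it is spanned by the brackets $[Y_{a_1},[\dots,Y_{a_k}]\dots]$. Each of these brackets has norm less than $r$, by the choice of $r_0$. Since longer brackets vanish, its exponential is the corresponding iterated commutator of the $\exp Y_a$, and so lies in $G_{gx}$.

Thus $\cX_{gx}\cap\mathfrak l$ is a lattice in $\mathfrak l$ of covolume at most $r^{\dim\mathfrak l}$. By (S1), $S$ preserves volume on $\mathfrak l$, so the same is true of $\cX_x\cap\mathfrak l$. Take $L=\exp\mathfrak l$. It is closed, being the product of a compact set and the discrete group $G_x\cap L$.
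\end{proof}

\section{Non-Divergence: Real Lie Groups}

\subsection{Negative drift of the height}\label{sec:drift}

We now fix the parameters. With $c_0$ as in Lemma~\ref{expand}, put
$$a=1+\E\,\ell(g_1),\qquad\kappa=\min\Big(1,\frac{c_0}{2J}\Big),\qquad p_0=\frac{\kappa}{10a}.$$
For a block length $n_0$, write
$$Q=an_0,\qquad s=\kappa n_0,\qquad\ell_k=\sum_{(k-1)n_0<i\leqslant kn_0}\ell(g_i).$$
Note that $s\leqslant Q$. By the law of large numbers and Lemma~\ref{expand}, we can choose $n_0$ so large that
\begin{equation}\label{choice1}
\E(\ell_1-Q)_+<s/4
\end{equation}
and
\begin{equation}\label{choice2}
\Prob(\ell_1>Q)+dJ\sup_{E,v}\Prob\big(\|g_{n_0}\cdots g_1v\|<2e^{Js}\|v\|\big)\leqslant p_0 .
\end{equation}
The supremum is over the quotients $E$ of Lemma~\ref{expand} and over $v\in E$. Finally, fix $A$ so large that Lemma~\ref{basic}, Proposition~\ref{infinite}, and Proposition~\ref{unique} with $B=2Q$ all apply. None of these choices depends on $\Gamma$, $x$ or $r$.

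\begin{lemma}\label{drift}
If $2Q<M(x)<\infty$, then $\Prob\big(M(x_{n_0})>M(x)-s\big)\leqslant p_0$.
\end{lemma}
\begin{proof}
Let $m=M(x)$ and $g=g_{n_0}\cdots g_1$. By Proposition~\ref{unique}, there are vectors $w_i\in\wedge^i\g$, for $1\leqslant i\leqslant d$, such that $v_\Delta$ is a multiple of $w_i$ for every $2Q$-critical $\Delta$ of rank $i$. By \eqref{choice2}, with probability at least $1-p_0$ we have $\ell(g)\leqslant\ell_1\leqslant Q$ and
$$\|gw_i+F_j\|\geqslant2e^{Js}\|w_i+F_j\|\qquad(1\leqslant i\leqslant d,\ 1\leqslant j\leqslant J).$$
Assume that this event occurs, and let $\Delta\in\cL_x$ have rank $i$.

If $\Delta$ is $2Q$-critical, Lemma~\ref{step}(2) gives $\|g\Delta\|_{m-s}\geqslant\|\Delta\|_m\geqslant\theta_i$. If it is not, Lemma~\ref{step}(1) gives
$$\|g\Delta\|_{m-s}\geqslant\|g\Delta\|_{m-2Q+\ell(g)}\geqslant\|\Delta\|_{m-2Q}\geqslant\theta_i .$$
Since $\cL_{gx}=g\cL_x$, we conclude that $M(gx)\leqslant m-s$.
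\end{proof}

\begin{proposition}\label{tight}
For every $\epsilon\in(0,1)$ there exists $R_\epsilon$, independent of $\Gamma$, $x$ and $r$, with the following property. If $M(x)<\infty$, then
$$\Prob\Big(M(x_n)>\big(M(x)-\kappa n/2\big)_++R_\epsilon\Big)\leqslant\epsilon\qquad\text{for all }n\geqslant0,$$
and almost surely $\{n:M(x_n)>R_\epsilon\}$ has upper density at most $\epsilon$. If $\mu$ has an exponential moment, one can take $R_\epsilon=C\log(2/\epsilon)$.
\end{proposition}
\begin{proof}
Put $M_k=M(x_{kn_0})$. This is finite by Lemma~\ref{basic}(3). Consider the event that $M_{k-1}>2Q$ and $M_k>M_{k-1}-s$. By Lemma~\ref{drift}, its conditional probability given the first $k-1$ blocks is at most $p_0$. After enlarging the probability space, we can therefore bound the indicators of these events from above by independent Bernoulli variables $b_k$ of mean $p_0$. Put
$$\xi_k=2Qb_k-s/4,\qquad\zeta_k=(\ell_k-Q)_+-s/4 .$$
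Each of these two sequences is independent and identically distributed. Both have negative mean, by the choice of $p_0$ and by \eqref{choice1}. We do not need the two sequences to be independent of each other.

We always have $M_k\leqslant M_{k-1}+\ell_k$. It follows that
$$M_k\leqslant\begin{cases}M_{k-1}-s/2+\xi_k+\zeta_k&\text{if }M_{k-1}>2Q,\\ 4Q+\xi_k+\zeta_k&\text{if }M_{k-1}\leqslant2Q.\end{cases}$$
Extend both sequences to all integer indices, and define
$$U_k=\sup_{j\leqslant k}\sum_{j<i\leqslant k}\xi_i,\qquad U'_k=\sup_{j\leqslant k}\sum_{j<i\leqslant k}\zeta_i .$$
These variables are nonnegative, and they are almost surely finite by the strong law. They satisfy $U_k\geqslant U_{k-1}+\xi_k$ and $U'_k\geqslant U'_{k-1}+\zeta_k$. By induction on $k$,
$$M_k\leqslant\max(M_0-ks/2,\ 4Q)+U_k+U'_k .$$
Hence, for $kn_0\leqslant n<(k+1)n_0$,
$$M(x_n)\leqslant\big(M(x)-\kappa n/2\big)_++5Q+U_k+U'_k+\ell_{k+1}.$$

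Each of the sequences $U_k$, $U'_k$ and $\ell_{k+1}$ is stationary and ergodic, and its law does not depend on $\Gamma$, $x$ or $r$. Choose $R$ such that each of these three variables exceeds $R$ with probability at most $\epsilon/3$, and put $R_\epsilon=5Q+3R$. The first claim is then immediate, and the second follows from the ergodic theorem.

If $\mu$ has an exponential moment, then so do $\ell_1$, $\xi_1$ and $\zeta_1$. The supremum of a random walk whose steps have negative mean and an exponential moment has an exponential tail. This gives the last claim.
\end{proof}

Define
$$c_\epsilon=(J+1)^{-1}e^{-A(D-1)-JR_\epsilon}.$$
Lemma~\ref{basic}(2) then says that
\begin{equation}\label{convert}
M(y)\leqslant R_\epsilon\quad\Longrightarrow\quad y\in X_{c_\epsilon r}.
\end{equation}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Take $r=\delta$. Then $M(x)=0$ by Lemma~\ref{basic}(1). The two estimates follow from Proposition~\ref{tight} and \eqref{convert}. When $R_\epsilon=C\log(2/\epsilon)$, the number $c_\epsilon$ is a constant times a power of $\epsilon$.
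\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
\begin{proof}
Take $r=\delta/c_\epsilon$, which is at most $r_0$. If $M(x)<\infty$, Proposition~\ref{tight} and \eqref{convert} give the first alternative, with the probability estimate valid for $n\geqslant2M(x)/\kappa$. If $M(x)=\infty$, Proposition~\ref{infinite} gives the second.
\end{proof}

\subsection{Proof of Theorem \ref{dense} and Corollary \ref{stationary}}
\begin{proof}[Proof of Theorem \ref{dense}]
Here $S=\Ad(G)$ and $(*)$ holds. Take $r=r_0$. Since $\g$ has no nonzero abelian ideal, Proposition~\ref{infinite} shows that $M(x)<\infty$. By Proposition~\ref{tight} and \eqref{convert}, it remains to prove that $M(x)\leqslant C\log(2/\eta)$. We may assume that $M(x)>2Q$.

For $1\leqslant i\leqslant d$, the $i$-dimensional subspaces of $\g$ that generate a nilpotent subalgebra form a compact subset of the Grassmannian. None of them is an ideal. So there exists $c>0$ such that $\|v+F_1\|\geqslant c\|v\|$ whenever $v$ is the wedge product of a basis of such a subspace.

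By Proposition~\ref{unique}, this applies to a $2Q$-critical subgroup $\Delta$. Since $x\in X_\eta$, we have $\|\Delta\|\geqslant\eta^d/C$ by \eqref{mink}. Therefore
$$1\geqslant\theta_{\rank\Delta}>\|\Delta\|_{M(x)-2Q}\geqslant e^{M(x)-2Q}\,c\,\eta^d/C,$$
which gives the required bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stationary}]
By stationarity, for every $n$,
$$\nu(\Omega_{\delta_\epsilon})=\int_\Omega\Prob\big(g_n\cdots g_1\omega\in\Omega_{\delta_\epsilon}\big)\,d\nu(\omega).$$
If $G_\omega$ is discrete, Theorem~\ref{dense} applied to $G/G_\omega$ shows that the integrand is at least $1-\epsilon$ for all large $n$. Fatou's lemma gives the first assertion. The last one follows from the formula $\delta_\epsilon=c\,\epsilon^Cr_0$, after enlarging the constant to cover $\delta\geqslant cr_0$.
\end{proof}

\section{Divergence: Positive Characteristic}\label{sec:charp}

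Write $\mathbb K=\mathbb F_q(\!(\varpi))$ and $\mathcal O=\mathbb F_q[\![\varpi]\!]$, with $|\varpi|=q^{-1}$ and $\vol(\mathcal O)=1$. A discrete additive subgroup of $\mathbb K^2$ can have new generators at every scale. The next lemma exploits this. It is analogous to the fact that almost every projection of a Besicovitch-type Cantor set has measure zero.

\begin{lemma}\label{block}
Let $i_0\geqslant0$ and $j\geqslant1$ be integers. There exist $i_1\geqslant i_0$ and $y_{i_0},\dots,y_{i_1}\in\mathbb K$ with the following property. For all $z\in\mathcal O$ outside a set of measure at most $2q^{-j}$, some nontrivial $\mathbb F_q$-linear combination of the elements
$$w_i=\varpi^{-i}+zy_i\qquad(i_0\leqslant i\leqslant i_1)$$
lies in $\varpi^j\mathcal O$.
\end{lemma}
\begin{proof}
Choose the $y_i$ independently, with $y_i$ uniformly distributed in $\varpi^{-i-j}\mathcal O$. Fix $z$ with $|z|=q^{-l}$, where $0\leqslant l<j$. The remaining $z\in\mathcal O$ form a set of measure $q^{-j}$.

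The $w_i$ are independent, and $w_i$ is uniformly distributed in $\varpi^{l-i-j}\mathcal O$. The quotient of this group by $\varpi^j\mathcal O$ has dimension $i+2j-l$ over $\mathbb F_q$, and it contains the images of $w_{i_0},\dots,w_{i-1}$. Suppose that these images are linearly independent. Then the image of $w_i$ falls in their span with conditional probability
$$q^{(i-i_0)-(i+2j-l)}\geqslant q^{-i_0-2j}.$$
This lower bound does not depend on $i$. So $w_{i_0},\dots,w_{i_1}$ are linearly independent modulo $\varpi^j\mathcal O$ with probability at most
$$\big(1-q^{-i_0-2j}\big)^{i_1-i_0+1},$$
which is less than $q^{-j}$ for large $i_1$. Fubini's theorem now provides a suitable choice of the $y_i$.
\end{proof}

\subsection{Proof of Theorem \ref{charp}}
\begin{proof}
The group $\mathcal G$ contains, as a closed unipotent subgroup, the Heisenberg group of upper unitriangular $3\times3$ matrices over $\mathbb K$. For $\SU(3)$ with $p$ odd, this is the unipotent radical of a Borel subgroup. In the Heisenberg group put
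$$u_t=1+tE_{12},\qquad n(x,y)=1+xE_{13}+yE_{23}.$$
The map $n$ embeds the additive group $\mathbb K^2$, and $u_t\,n(x,y)\,u_{-t}=n(x+ty,y)$.

Apply Lemma~\ref{block} successively with $j=1,2,\dots$. This splits the nonnegative integers into consecutive finite blocks $I_1,I_2,\dots$, and gives elements $y_i$ for $i\in I_j$. Choose $t_j\in\mathbb K$ with $T_j=|t_j|\to\infty$, so large that $|y_i/t_j|\leqslant q^{-j}$ for all $i\in I_j$. Let $\Lambda$ be the $\mathbb F_q$-span of the vectors
$$(\varpi^{-i},\,y_i/t_j)\qquad(j\geqslant1,\ i\in I_j),$$
and let $\Gamma=n(\Lambda)$. Any nontrivial combination of these vectors has first coordinate of absolute value at least $1$. So the vectors are linearly independent, and $\Gamma$ is discrete.

Let $t=zt_j$ with $z\in\mathcal O$ outside the exceptional set of Lemma~\ref{block} for the block $I_j$. The combination given by that lemma is a nonzero vector $(x,y)\in\Lambda$ with
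$$|x+ty|\leqslant q^{-j},\qquad|y|\leqslant q^{-j}.$$
For large $j$, the nontrivial element $n(x+ty,y)$ of $u_t\Gamma u_{-t}$ therefore lies in $\mathcal N$. Such $t$ make up a proportion at least $1-2q^{-j}$ of the ball $\{|t|\leqslant T_j\}$.
\end{proof}

\end{document}
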